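\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\;{\rm d}}
\newcommand{\CC}{\mathcal C}
\begin{document}

\title[Blowup for a parabolic-parabolic chemotaxis system]{Finite time blowup with finite mass profiles for a parabolic-parabolic chemotaxis system with critical diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The parabolic-parabolic Patlak-Keller-Segel system with critical porous medium diffusion has global solutions in $\RR^d$ below a critical mass $M_c$. Above $M_c$, finite time blowup was known for radially symmetric solutions in dimensions $3$ and $4$. We construct blowing-up solutions in every dimension $d\ge3$ and for every mass above $M_c$, in the whole space and in any smooth bounded domain. They collapse onto finitely many prescribed points, with arbitrary masses larger than $M_c$, at the rate $(T-t)^{-d/2}$ and with compactly supported self-similar profiles.
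\end{abstract}

\maketitle

\section{Introduction}

The Patlak-Keller-Segel system models cells which move at random and climb the gradient of a chemical that they produce themselves \cite{KS70,P53}. In the plane, diffusion and attraction have the same strength, and the total mass decides whether the cells may gather at a point in finite time. The same balance is achieved in dimension $d\ge3$ by a porous medium diffusion with exponent $m=2(d-1)/d$. The density $\rho$ of the cells and the concentration $c$ of the chemical then solve
\begin{equation}\label{PKS}
\left\{
\begin{array}{l}
\partial_t\rho={\rm div}\left(\nabla\rho^m-\rho\,\nabla c\right),\vspace{.2cm}\\
\tau\,\partial_t c=\Delta c-\alpha\,c+\rho\,,
\end{array}
\right.\qquad (t,x)\in(0,T)\times\Omega\,,
\end{equation}
where $\tau\ge0$ is a relaxation time and $\alpha\ge0$ a degradation rate. The set $\Omega$ is either $\RR^d$ or a smooth bounded domain. In the latter case we impose a no-flux condition on $\rho$ and a homogeneous Neumann or Dirichlet condition on $c$. The mass $M=\|\rho(t)\|_1$ is conserved.

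\smallskip

Consider first the parabolic-elliptic case $\tau=\alpha=0$ in $\RR^d$. Blanchet, Carrillo and Lauren\c cot \cite{BCL09} identified a mass $M_c$ such that solutions are global for $M\le M_c$, while those with negative free energy, which exist for all $M>M_c$, blow up. Radial solutions with positive energy are treated in \cite{BK13}. Blanchet and Lauren\c cot \cite{BL09} then discovered that blowup can be self-similar with a compactly supported profile, so that the whole mass collapses to a point. They observed that the chemical potential is constant on the support of such a profile. This turns the problem into a shooting problem for $\Delta u+u^{d/(d-2)}-1=0$. The masses of their non-increasing profiles range from $M_c$ to a second, finite, threshold $M_2$.

\smallskip

Much less is known in the parabolic-parabolic case $\tau>0$. Global weak solutions exist in $\RR^d$ for $M<M_c$ \cite{BL13}. For linear diffusion, finite time blowup is established in \cite{HV97,Wi13}, see also \cite{LZ26}, and for other supercritical diffusions in \cite{CS12,HIY18}. These results do not reach the exponent $m=2(d-1)/d$ with $d\ge 3$. For that exponent, Lauren\c cot and Mizoguchi \cite{LM17} proved that radially symmetric solutions with sufficiently negative energy blow up in finite time, in $\RR^d$ or in a ball, provided that $d\in\{3,4\}$ and $\alpha>0$. It is also known that blowup has to be faster than $(T-t)^{-1}$ \cite{ILM17}. As far as we know, it has remained open whether any solution blows up in finite time when $d\ge5$, or in a domain without symmetry. Nor has a blowup rate or profile been identified in any dimension.

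\smallskip

We answer these questions by carrying the idea of \cite{BL09} over to $\tau>0$. It does not apply as it stands, because \eqref{PKS} has no scaling invariance: on a length scale $\lambda$, the cells react in a time $\lambda^d$ and the chemical in a time $\tau\lambda^2$. However, for small $\lambda$ the cells are the faster of the two, and should stay in equilibrium with the chemical. The chemical potential is then again constant on the support of $\rho$, to leading order, and the scale is
\begin{equation}\label{lambda}
\lambda(t):=\left(\frac{T-t}{\tau}\right)^{1/2}.
\end{equation}

By a solution on $[0,T)$ we mean a pair of non-negative continuous functions with the following properties for all $T'<T$. The function $\rho$ has compact support in $[0,T']\times\Omega$, satisfies $\rho^m\in L^2(0,T';H^1(\Omega))$, and solves the first equation in the sense of distributions. The function $c$ is a bounded classical solution of the second equation on $(0,T']$.

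\begin{theorem}[Finite time blowup with prescribed points and masses]\label{th:main}
Let $d\ge3$, $\tau>0$ and $\alpha\ge0$. Consider distinct points $x_1,\dots,x_n$ of $\Omega$ and masses $M_1,\dots,M_n$ in $(M_c,\infty)$. There are positive constants $\kappa,\varrho,C,T_0$ and radially symmetric non-increasing functions $\Phi_j\ge0$ and $\Psi_j>0$, with $\Phi_j$ compactly supported and $\|\Phi_j\|_1=M_j$, for which the following holds.

For every $T\in(0,T_0)$, the system \eqref{PKS} has a solution on $[0,T)$ with initial data in $\CC^1_c(\Omega)\times\CC^2_c(\Omega)$ such that $\rho(t)$ vanishes outside the balls $B(x_j,C\lambda(t))$, has mass $M_j$ in the $j$-th ball, and satisfies
\begin{equation}\label{conv}
\left|\lambda^d\rho(t,x_j+\lambda y)-\Phi_j(y)\right|+\left|\lambda^{d-2}c(t,x_j+\lambda y)-\Psi_j(y)\right|\le C\,(T-t)^\kappa
\end{equation}
for $t\in[0,T)$, $\lambda=\lambda(t)$ and $|y|\le\varrho/\lambda$. In particular, as $t\to T$,
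$$
(T-t)^{d/2}\,\|\rho(t)\|_\infty\longrightarrow\tau^{d/2}\max_j\Phi_j(0)>0\,,\qquad \rho(t)\rightharpoonup\sum_{j=1}^nM_j\,\delta_{x_j}\,.
$$
\end{theorem}

Together with \cite{BL13}, Theorem~\ref{th:main} shows that $M_c$ is the critical mass of the parabolic-parabolic system in $\RR^d$ for all $d\ge3$. It also shows that the mass absorbed by a blowup point is not quantized, and that the second threshold of \cite{BL09} disappears when $\tau>0$.

Several ingredients of the proof are borrowed. The reduction to a shooting problem and its comparison with the Lane-Emden equation come from \cite{BL09}, and the shooting sets are in the spirit of \cite{BLP81}. Models in which the cells are in instantaneous equilibrium with the chemical were studied in the plane in \cite{KS07,Wo97}. We also use the similarity variables of \cite{GK85} and the relative entropy of \cite{CJMTU}. Finally, we remove finitely many modes by adjusting the initial datum, as is customary in blowup constructions \cite{Br92,MZ97}.

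\section{Asymptotically self-similar profiles}\label{sec:prof}

Throughout the paper $\tau>0$, $B_r:=B(0,r)$, and
$$
p:=\frac{d}{d-2}=\frac1{m-1}\,,\qquad \beta:=\frac{d-2}2\,,\qquad G(\xi):=\left(\frac{m-1}{m}\,\xi_+\right)^p.
$$
Thus $\beta(p-1)=1$, $p\beta=\beta+1$ and $(G^m)'=G$. The norms $\|\cdot\|_{\CC^k}$ and $\|\cdot\|_{\CC^\gamma}$ are taken over $\RR^d$ and include the supremum norm.

Given $T>0$ and $x_0\in\Omega$, we set $s:=-2\ln\lambda(t)$, $y:=(x-x_0)/\lambda(t)$, and
\begin{equation}\label{ssv}
\rho(t,x)=\lambda(t)^{-d}\,U(s,y)\,,\qquad c(t,x)=\lambda(t)^{2-d}\,V(s,y)\,.
\end{equation}
Then \eqref{PKS} becomes
\begin{align}
\e(s)\,\partial_sU&={\rm div}\left(\nabla U^m-U\,\nabla\left[V+\e(s)\,\frac{|y|^2}4\right]\right),\label{eqU}\\
\partial_sV&=\mathcal L_0V-\alpha e^{-s}V+U\,,\label{eqV}
\end{align}
where
$$
\e(s):=\frac{e^{-\beta s}}\tau\,,\qquad \mathcal L_0:=\Delta-\frac y2\cdot\nabla-\beta\,.
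$$
Letting formally $s\to\infty$, we look for a steady state $(\Phi,\Psi)$ in which the flux $\nabla\Phi^m-\Phi\nabla\Psi$ vanishes. This leads to
\begin{equation}\label{prof}
\mathcal L_0\Psi+\Phi=0\,,\qquad \Phi=G(\Psi-\mu)\quad\mbox{ in }\RR^d\,,
\end{equation}
for some constant $\mu>0$. The function $|y|^{2-d}$ solves $\mathcal L_0\Psi=0$ away from the origin. We call $(\Phi,\Psi)$ a \emph{profile of mass $M$} if \eqref{prof} holds, $\|\Phi\|_1=M$, the function $\Psi\in\CC^2(\RR^d)$ is radially symmetric with $\partial_r\Psi<0$ for $r>0$, and there is $R>0$ such that
\begin{equation}\label{tail}
\Psi(y)=\mu\left(\frac R{|y|}\right)^{d-2}\quad\mbox{ for }\;|y|\ge R\,.
\end{equation}
The support of $\Phi$ is then $\overline{B_R}$.

\begin{proposition}\label{pr:prof}
For every $M>M_c$ there is a profile of mass $M$.
\end{proposition}

\begin{remark}
There is no profile of mass $M\le M_c$. Indeed, the function $\Lambda:=y\cdot\nabla\Psi+(d-2)\Psi$ has compact support, $\Lambda(0)>0$, and $-\Delta\Psi-\Phi=-\Lambda/2$. Multiplying by $\Lambda$ and using $\Phi\nabla\Psi=\nabla\Phi^m$, we get
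$$
\frac{\|\Phi\|_m^m}{m-1}+\frac{\|\nabla\Psi\|_2^2}2-\int\Phi\Psi\dd y=-\frac{\|\Lambda\|_2^2}{2(d-2)}<0\,.
$$
The left-hand side is at least $\|\Phi\|_m^m/(m-1)-\frac12\int\Phi\,(-\Delta)^{-1}\Phi\dd y$, which is non-negative for $M\le M_c$ by \cite{BCL09}.
\end{remark}

To remove the constants from \eqref{prof}, we put $K_d:=(m/(m-1))^{d/2}$ and
\begin{equation}\label{norm}
\mu=K_d\,\nu\,,\qquad \Psi(y)=K_d\,\big(u(|y|)+\nu\big)\,,\qquad \Phi(y)=K_d\,u_+(|y|)^p\,.
\end{equation}
Then \eqref{prof} reads
\begin{equation}\label{ode}
u''+\left(\frac{d-1}r-\frac r2\right)u'+f_\nu(u)=0\,,\qquad f_\nu(u):=u_+^p-\beta\,(u+\nu)\,.
\end{equation}
Up to scaling, this is the equation of \cite{BL09} with the additional terms $-ru'/2-\beta u$. Because of them, $\nu$ can no longer be scaled out and is a second shooting parameter.

We shall compare $u$ with the Lane-Emden function $w$, defined by
\begin{equation}\label{LE}
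w''+\frac{d-1}r\,w'+w_+^p=0\,,\qquad w(0)=1\,,\quad w'(0)=0\,.
\end{equation}
It satisfies $w''(0)<0$ and $w'<0$ on $(0,\infty)$, and it vanishes at a finite point $r_*$ \cite{Fo31}. By \cite{BCL09}, $M_c$ is the mass of the steady state $K_d\,w_+^p$ of the parabolic-elliptic system, that is,
$$
M_c=K_d\,\mathcal M_c\,,\qquad \mathcal M_c:=\int_{\RR^d}w_+(|y|)^p\dd y\,.
$$

\section{An auxiliary shooting problem}\label{sec:ode}

For $\nu>0$, the function $f_\nu$ has exactly two zeros, $-\nu$ and some $a_0(\nu)>0$. It is negative between them and positive on $(a_0(\nu),\infty)$. The map $a_0$ is continuous, tends to infinity with $\nu$, and satisfies
\begin{equation}\label{a0}
a_0(\nu)^{p-1}=\beta\left(1+\frac\nu{a_0(\nu)}\right)>\beta\,.
\end{equation}
For $(\nu,a)$ in $\mathcal D:=\{\nu>0\,,\ a>a_0(\nu)\}$, let $u$ be the solution to \eqref{ode} with $u(0)=a$ and $u'(0)=0$. The quantity $E:=(u'^2+u^2)/2+u_+^{p+1}/(p+1)$ satisfies $E'\le C(1+r)(E+\nu^2)$, so that $u$ is defined on $[0,\infty)$. It depends continuously on $(\nu,a)$ in $\CC^2_{\rm loc}([0,\infty))$, and $u''(0)=-f_\nu(a)/d<0$.

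We begin with a Sturm-type bound on decreasing solutions.

\begin{lemma}\label{le:sturm}
If $u'<0$ on $(0,L]$, then $u_+(L)^{p-1}\le\beta+2^{d+4}L^{-2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:sturm}]
The function $\vartheta:=-u'/r$ is continuous and positive on $[0,L]$. By \eqref{ode} it satisfies $r\vartheta'=f_\nu(u)-d\,\vartheta+r^2\vartheta/2$. Differentiating once more gives
$$
(\varpi\vartheta')'+p\,(u_+^{p-1}-\beta)\,\varpi\,\vartheta=0\,,\qquad \varpi(r):=r^{d+1}e^{-r^2/4}\,,
$$
and $\varpi\vartheta'\to0$ as $r\to0$. We multiply by $(L-r)^2/\vartheta$ and integrate to obtain
\begin{align*}
p\int_0^L(u_+^{p-1}-\beta)(L-r)^2\varpi\dd r&=\int_0^L\left[-2(L-r)\frac{\vartheta'}\vartheta-(L-r)^2\frac{\vartheta'^2}{\vartheta^2}\right]\varpi\dd r\\
&\le\int_0^L\varpi\dd r\,.
\end{align*}
Since $\varpi(r/2)\ge2^{-d-1}\varpi(r)$, we also have
$$
\int_0^L(L-r)^2\varpi\dd r\ge\frac{L^2}4\int_0^{L/2}\varpi\dd r\ge\frac{L^2}{2^{d+4}}\int_0^L\varpi\dd r\,.
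$$
The claim follows because $u\ge u(L)$ on $[0,L]$ and $p>1$.
\end{proof}

We now split $\mathcal D$ into the three sets
\begin{align*}
\mathcal P&:=\{\,u>-\nu\mbox{ on }[0,r]\mbox{ and }u'(r)>0\,,\mbox{ for some }r>0\,\}\,,\\
\mathcal N&:=\{\,u'<0\mbox{ on }(0,r]\mbox{ and }u(r)<-\nu\,,\mbox{ for some }r>0\,\}\,,\\
\mathcal N_0&:=\mathcal D\setminus(\mathcal P\cup\mathcal N)\,.
\end{align*}
The sets $\mathcal P$ and $\mathcal N$ are disjoint. They are open by continuous dependence and the inequality $u''(0)<0$. The elements of $\mathcal N_0$ give profiles, as we show next.

\begin{lemma}\label{le:N0}
If $(\nu,a)\in\mathcal N_0$, then $u'<0$ on $(0,\infty)$, the function $u$ has a zero $R$, and $r^{d-2}(u+\nu)$ is non-decreasing on $(0,\infty)$ and constant on $[R,\infty)$. Furthermore,
$$
\mathcal M(\nu,a):=\int_{\RR^d}u_+(|y|)^p\dd y
$$
is continuous on $\mathcal N_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:N0}]
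Let $(0,r_1)$ be the maximal interval on which $u'<0$ and $u>-\nu$, and suppose that $r_1<\infty$. As $u$ is not constant, $u'$ and $f_\nu(u)$ cannot both vanish at $r_1$. If $u(r_1)=-\nu$, then $u'(r_1)<0$ and $(\nu,a)\in\mathcal N$. Otherwise $u'(r_1)=0$ and $u''(r_1)>0$, so that $(\nu,a)\in\mathcal P$. Hence $r_1=\infty$.

By Lemma~\ref{le:sturm} and \eqref{a0}, $u$ decreases to a limit $\ell\in[-\nu,a_0(\nu))$. If $\ell>-\nu$, there is $\eta>0$ such that $f_\nu(u)\le-\eta$ for large $r$. The negative function $r^{d-1}e^{-r^2/4}u'$ then has derivative at least $\eta\,r^{d-1}e^{-r^2/4}$, whence
$$
r^{d-1}e^{-r^2/4}u'(r)\le-\eta\int_r^\infty t^{d-1}e^{-t^2/4}\dd t\le-2\eta\,r^{d-2}e^{-r^2/4}\,.
$$
Thus $u'\le-2\eta/r$ for large $r$, which is impossible as $u$ is bounded. Therefore $\ell=-\nu$ and $u$ has a zero $R$.

Next, $\Xi:=ru'+(d-2)(u+\nu)$ satisfies
$$
\big(r^{d-2}(u+\nu)\big)'=r^{d-3}\,\Xi\,,\qquad \big(e^{-r^2/4}\,\Xi\big)'=-r\,e^{-r^2/4}\,u_+^p\,.
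$$
On $[R,\infty)$ the function $\Xi$ is thus a multiple of $e^{r^2/4}$, and this multiple is zero because $u$ is bounded. The second identity then gives $\Xi\ge0$ on $[0,R]$.

Finally, the inequality $u(R+1)<0$ persists for nearby parameters. For those in $\mathcal N_0$, the function $u_+$ is therefore supported in $[0,R+1]$, and the continuity of $\mathcal M$ follows.
\end{proof}

It remains to describe the situation near the boundary of $\mathcal D$.

\begin{lemma}\label{le:ends}
Let $0<\nu_1<\nu_2$.
\begin{itemize}
\item[(i)] There is $A>0$ such that $(\nu,a)\in\mathcal N$ for $\nu\in(0,\nu_2]$ and $a\ge A$.
\item[(ii)] There is $\eta>0$ such that $(\nu,a_0(\nu)+\eta)\in\mathcal P$ for $\nu\in[\nu_1,\nu_2]$.
\item[(iii)] Along any sequence in $\mathcal N_0$, we have $\mathcal M\to\mathcal M_c$ if $\nu\to\infty$, and $\mathcal M\to\infty$ if $\nu\to0$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:ends}]
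As in \cite{BL09}, we use the rescaled function $\tilde u(r):=a^{-1}u(a^{-(p-1)/2}r)$. It satisfies $\tilde u(0)=1$, $\tilde u'(0)=0$, and
\begin{equation}\label{resc}
\tilde u''+\frac{d-1}r\,\tilde u'+\tilde u_+^p-\omega=a^{1-p}\left(\frac r2\,\tilde u'+\beta\tilde u\right),\qquad \omega:=\frac{\beta\nu}{a^p}\in(0,1)\,.
\end{equation}

(i) As $a\to\infty$, the function $\tilde u$ converges to $w$ in $\CC^2([0,r_*+1])$, uniformly for $\nu\le\nu_2$. For large $a$ we thus have $\tilde u'<0$ on $(0,r_*+1]$ and $\tilde u(r_*+1)<-\nu/a$.

(ii) By \eqref{a0} we can choose $L$ such that $a_0(\nu)^{p-1}>\beta+2^{d+4}L^{-2}$ on $[\nu_1,\nu_2]$. If $\eta$ is small and $a=a_0(\nu)+\eta$, then $u$ is close to the constant solution $a_0(\nu)$ on $[0,L]$, uniformly in $\nu\in[\nu_1,\nu_2]$. In particular $u>0$ on $[0,L]$, and $u'$ vanishes in $(0,L]$ by Lemma~\ref{le:sturm}. This excludes $\mathcal N$ and $\mathcal N_0$.

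(iii) Let first $\nu\to\infty$, so that $a\to\infty$. Along a subsequence, $\omega\to\omega_\infty\in[0,1]$ and $\tilde u$ converges in $\CC^2_{\rm loc}$ to a non-increasing solution $\tilde w$ of
$$
(r^{d-1}\tilde w')'=r^{d-1}(\omega_\infty-\tilde w_+^p)\,,\qquad \tilde w(0)=1\,,\quad\tilde w'(0)=0\,.
$$
Lemma~\ref{le:sturm} gives $\tilde w_+(r)^{p-1}\le2^{d+4}r^{-2}$. If $\omega_\infty$ were positive, $\tilde w'$ would therefore be positive for large $r$. Hence $\omega_\infty=0$ and $\tilde w=w$. In particular, $\tilde u_+$ is eventually supported in $[0,r_*+1]$. Since $d(p-1)/2=p$, we conclude that $\mathcal M=\int\tilde u_+(|y|)^p\dd y\to\mathcal M_c$.

Let now $\nu\to0$. Then $a$ is bounded by (i), and $a>\beta^\beta$ by \eqref{a0}. Thus $f_\nu(u)$ is uniformly bounded, and there is a fixed $r_0>0$ such that $u(r_0)\ge\beta^\beta/2$. By Lemma~\ref{le:N0},
$$
u(r)\ge\frac{\beta^\beta}2\left(\frac{r_0}r\right)^{d-2}-\nu\quad\mbox{ for }\;r\ge r_0\,.
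$$
As $p(d-2)=d$, it follows that $\mathcal M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:prof}]
By \eqref{norm} and Lemma~\ref{le:N0}, we have to find a point of $\mathcal N_0$ at which $\mathcal M$ equals $\mathcal M_*:=M/K_d>\mathcal M_c$. Lemma~\ref{le:ends}~(iii) provides $\nu_1<\nu_2$ such that $\mathcal M>\mathcal M_*$ on $\mathcal N_0\cap\{\nu=\nu_1\}$ and $\mathcal M<\mathcal M_*$ on $\mathcal N_0\cap\{\nu=\nu_2\}$. Take $\eta$ and $A$ from Lemma~\ref{le:ends}, and consider the curvilinear rectangle
$$
\mathcal R:=\{\nu_1\le\nu\le\nu_2\,,\ a_0(\nu)+\eta\le a\le A\}\,.
$$
The continuous function $F_1:={\rm dist}(\cdot,\mathcal R\setminus\mathcal N)-{\rm dist}(\cdot,\mathcal R\setminus\mathcal P)$ is negative on the lower side of $\mathcal R$ and positive on the upper side. Its zero set in $\mathcal R$ is $\mathcal R\cap\mathcal N_0$.

Let $F$ be a continuous extension of $\mathcal M-\mathcal M_*$ from this compact set to $\mathcal R$, and put $F_2:=F+K(\nu_1+\nu_2-2\nu)|F_1|$. By compactness, for large $K$ the function $F_2$ is positive on the side $\nu=\nu_1$ and negative on the side $\nu=\nu_2$. The Poincar\'e-Miranda theorem gives a common zero of $F_1$ and $F_2$, which is the required point.
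\end{proof}

\section{An auxiliary porous medium equation}\label{sec:pme}

In this section and the next, we fix a profile $(\Phi,\Psi)$ of mass $M$, with parameters $\mu$ and $R$. Our aim here is to show that, in a given potential close to $\Psi$, the cells follow their instantaneous equilibrium. No symmetry is assumed.

We write $\Psi(r)$ for the value of $\Psi$ on $\partial B_r$, and fix $\eta_0\in(0,1)$ such that
\begin{equation}\label{eta0}
4\eta_0<\min\left\{\mu-\Psi(R+1)\,,\ \Psi(R/2)-\mu\,,\ \min_{[R/2,R+1]}|\partial_r\Psi|\right\}.
\end{equation}
If $\|\omega\|_\infty\le\eta_0$, there is by monotonicity a unique $\mu_\omega$ such that
$$
\Phi_\omega:=G(\Psi+\omega-\mu_\omega)
$$
has mass $M$, and $|\mu_\omega-\mu|\le\|\omega\|_\infty$. The derivative of $\omega\mapsto\Phi_\omega$ at zero will turn out to be
$$
\mathcal B\omega:=Q\left(\omega-\frac{\int Q\,\omega\dd y}{\int Q\dd y}\right),\qquad Q:=G'(\Psi-\mu)\,.
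$$
The function $Q$ is supported in $\overline{B_R}$. Both $Q$ and $G'$ are locally H\"older continuous with exponent $\delta:=\min\{1,p-1\}$.

Let $s_0\ge0$ be such that $\e(s_0)\le1$. We consider Lipschitz functions $\omega$ on $[s_0,\infty)\times\RR^d$ satisfying, for some function $b$,
\begin{equation}\label{hyp}
|\omega|+|\nabla\omega|+|D^2\omega|\le\eta_0\,,\qquad |\partial_s\omega|\le b(s)\le\eta_0\,,\qquad\int_{s_0}^\infty b\dd s\le\eta_0\,,
\end{equation}
and study
\begin{equation}\label{pme}
\e(s)\,\partial_sU={\rm div}\left(\nabla U^m-U\nabla W\right),\qquad W:=\Psi+\omega\,,\qquad U(s_0)=\Phi_{\omega(s_0)}\,.
\end{equation}
In the time variable $\sigma:=\int_{s_0}^s\e^{-1}$, this is the porous medium equation with a drift which is bounded and Lipschitz continuous in space. We use two known facts about it.

\begin{itemize}
\item[(F1)] There is a unique non-negative weak solution which, on bounded time intervals, belongs to $L^\infty\cap\CC(L^1)$ with $U^m\in L^2(H^1)$. It conserves mass, and weak sub- and supersolutions in this class obey the comparison principle. Existence follows by parabolic regularization, and comparison by the duality method, see \cite{BH86,Va07}. The drift enters the duality method only through the bound on $\iint a|\Delta\phi|^2$ for solutions of $\partial_\sigma\phi+a\Delta\phi+\nabla W\cdot\nabla\phi=0$. This bound is obtained by multiplying by $\Delta\phi$ and only requires $D^2W\in L^\infty$.
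\item[(F2)] A bounded non-negative weak solution in a unit cylinder in the variables $(\sigma,y)$ is H\"older continuous in the cylinder of half the size. The exponent and the norm depend only on $d$ and on upper bounds for $U$ and $|\nabla W|$ \cite{KZ18}.
\end{itemize}

\begin{proposition}\label{pr:pme}
There are $\gamma\in(0,\delta/2]$, $\theta>0$ and $C>0$, depending only on $d$, $\tau$ and the profile, with the following property. If $\omega$ satisfies \eqref{hyp}, the solution $U$ to \eqref{pme} is supported in $B_{R+1}$, and
\begin{equation}\label{track}
\|U(s)-\Phi-\mathcal B\omega(s)\|_{\CC^\gamma}\le C\left(e^{-\theta s}+\|\omega(s)\|_{W^{1,\infty}}^{1+\gamma}\right),\qquad s\ge s_0\,.
\end{equation}
If functions $\omega_k$ satisfying \eqref{hyp} converge uniformly to $\omega$, the corresponding solutions converge locally uniformly to $U$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{pr:pme}]
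We put $\bar U(s):=\Phi_{\omega(s)}$.

\smallskip
\noindent\emph{Step 1: confinement.} Define
$$
\mu^\pm(s):=\mu_{\omega(s_0)}\mp\int_{s_0}^sb\,,\qquad U^\pm:=G(W-\mu^\pm)\,.
$$
Since $(G^m)'=G$, the flux $\nabla(U^\pm)^m-U^\pm\nabla W$ vanishes. Moreover $\pm\partial_sU^\pm\ge0$ by \eqref{hyp}. Hence $U^-\le U\le U^+$ by (F1). As $|\omega|+|\mu^\pm-\mu|\le3\eta_0$, we deduce from \eqref{eta0} that
\begin{equation}\label{conf}
U\le C\,,\qquad {\rm supp}\,U(s)\subset B_{R+1}\,,\qquad U\ge G(\eta_0)\ \mbox{ in }B_{R/2}\,.
\end{equation}
Extending $U$ and $W$ to $\sigma<0$ by their initial values, we obtain a weak solution for all $\sigma\in\RR$. By (F2), there is thus $\gamma_0\in(0,1)$ such that $U$ is uniformly $\gamma_0$-H\"older continuous in $(\sigma,y)$. In particular,
\begin{equation}\label{holder}
\|U(s)\|_{\CC^{\gamma_0}}\le C\,,\qquad s\ge s_0\,.
\end{equation}

\smallskip
\noindent\emph{Step 2: the dissipation controls the distance to equilibrium.} Let
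$$
J:=\nabla U^m-U\nabla W\,,\qquad I(s):=\int_{\{U>0\}}\frac{|J|^2}U\dd y\,.
$$
We claim that, for almost every $s$,
\begin{equation}\label{poinc}
\|U-\bar U\|_1\le C\,I^{1/(2m)}\,.
\end{equation}
In $B_{R/2}$, the function $\phi:=W-\frac m{m-1}U^{m-1}$ takes its values in $[\mu^+,\mu^-]$, and $\nabla\phi=-J/U$. Let $\hat\mu$ be its mean value over $B_{R/2}$, and put $\hat U:=G(W-\hat\mu)$, which is supported in $B_{R+1}$. We have $|U^m-\hat U^m|\le C|\phi-\hat\mu|$ in $\overline{B_{R/2}}$. The Poincar\'e and trace inequalities and \eqref{conf} then give
$$
\|U^m-\hat U^m\|_{L^1(B_{R/2})}+\|U^m-\hat U^m\|_{L^1(\partial B_{R/2})}\le C\,I^{1/2}\,.
$$
Along almost every ray from the origin,
$$
\partial_r(U^m-\hat U^m)=(U-\hat U)\,\partial_rW+J\cdot\frac y{|y|}\,.
$$
For $r\in[R/2,R+1]$ we have $\partial_rW\le0$ by \eqref{eta0}, and therefore $\partial_r|U^m-\hat U^m|\le|J|$. Integrating, and using $\|J\|_1\le(MI)^{1/2}$, we find $\|U^m-\hat U^m\|_1\le CI^{1/2}$. Since $|U-\hat U|^m\le|U^m-\hat U^m|$, this implies $\|U-\hat U\|_1\le CI^{1/(2m)}$. Finally, $\hat U$ and $\bar U$ are ordered, while $U$ and $\bar U$ have the same mass. Thus $\|\hat U-\bar U\|_1\le\|U-\hat U\|_1$, and \eqref{poinc} follows.

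\smallskip
\noindent\emph{Step 3: relaxation.} For $\varphi\ge0$ of mass $M$, let
$$
\mathcal E(s,\varphi):=\int\left(\frac{\varphi^m}{m-1}-\varphi\,W(s)\right)\dd y\,.
$$
Then
$$
\mathcal E(s,\varphi)-\mathcal E(s,\bar U)=\int\left(\frac{\varphi^m-\bar U^m-m\bar U^{m-1}(\varphi-\bar U)}{m-1}+(\mu_{\omega(s)}-W)_+\,\varphi\right)\dd y\,.
$$
Hence $\bar U(s)$ minimizes $\mathcal E(s,\cdot)$, and the minimum value is a Lipschitz function of $s$ with constant $M\eta_0$. Moreover, since $m<2$ and $U$ and $\bar U$ are bounded, $H(s):=\mathcal E(s,U(s))-\mathcal E(s,\bar U(s))$ satisfies
\begin{equation}\label{H}
C^{-1}\|U-\bar U\|_2^2\le H\le C\,\|U-\bar U\|_1\,.
\end{equation}

For $k>0$, the function $\frac m{m-1}(U^{m-1}-k)_+$ is a Lipschitz function of $U^m$. We may thus test \eqref{pme} with $\frac m{m-1}(U^{m-1}-k)_+-W$ and use the chain rule of \cite{AL83}. Letting $k\to0$, and noting that $J=0$ almost everywhere on $\{U=0\}$, we obtain
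\begin{equation}\label{energy}
\frac{\rm d}{{\rm d}s}\,\mathcal E(s,U(s))=-\frac{I}{\e}-\int U\,\partial_s\omega\dd y\,.
\end{equation}
Combining \eqref{poinc}, \eqref{H} and \eqref{energy} gives
$$
H'\le2M\eta_0-\frac{H^{2m}}{C\,\e}\,,\qquad H(s_0)=0\,.
$$
As $\e\le1$, the derivative of $K\e^{1/(2m)}$ is at least $-\beta K$. This function is therefore a supersolution when $K^{2m}\ge C(2M\eta_0+\beta K)$. Consequently $\|U-\bar U\|_2\le C\e^{1/(4m)}$. We set $\gamma:=\min\{\gamma_0,\delta\}/2$ and interpolate with \eqref{holder}, which $\bar U$ also satisfies. This gives $\theta>0$ such that
\begin{equation}\label{relax}
\|U(s)-\bar U(s)\|_{\CC^\gamma}\le Ce^{-\theta s}\,.
\end{equation}

\smallskip
\noindent\emph{Step 4: linearization.} Fix $s$ and write $\omega=\omega(s)$, $N:=\|\omega\|_{W^{1,\infty}}$ and $\tilde\omega:=\omega-\mu_\omega+\mu$. Then
$$
\Phi_\omega-\Phi=Q\,\tilde\omega+\Gamma\,,\qquad \Gamma:=\tilde\omega\int_0^1\left[G'(\Psi-\mu+t\tilde\omega)-Q\right]\dd t\,.
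$$
The function $\Gamma$ is supported in $B_{R+1}$, is bounded by $CN^{1+\delta}$, and has $\delta$-H\"older seminorm at most $CN$. By interpolation, $\|\Gamma\|_{\CC^\gamma}\le CN^{1+\delta-\gamma}\le CN^{1+\gamma}$. Since $\Phi_\omega$ and $\Phi$ have the same mass,
$$
Q\,\tilde\omega=\mathcal B\omega-Q\,\frac{\int\Gamma\dd y}{\int Q\dd y}\,.
$$
Together with \eqref{relax}, this proves \eqref{track}.

\smallskip
\noindent\emph{Step 5: continuity.} The bound on $D^2\omega_k$ ensures that $\nabla\omega_k\to\nabla\omega$ uniformly, and the initial data converge uniformly too. On bounded time intervals, the solutions $U_k$ are equicontinuous by Step~1, and $U_k^m$ is bounded in $L^2(H^1)$ by \eqref{energy}. Every cluster point of $(U_k)$ is thus a weak solution to \eqref{pme}, and equals $U$ by (F1).
\end{proof}

\section{An auxiliary linear equation}\label{sec:lin}

Proposition~\ref{pr:pme} suggests that, to leading order, $v=V-\Psi$ solves
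\begin{equation}\label{lin}
\partial_sv=\mathcal L_0v+\mathcal Bv+F\,,\qquad s>s_0\,,
\end{equation}
with a small source $F$. The operator $\mathcal L_0+\mathcal B$ is non-local, and we do not compute its spectrum. It will be enough to know that it has only finitely many modes which grow or decay slowly. Let $X$ be the space of continuous functions on $\RR^d$ which vanish at infinity, with the supremum norm.

\begin{proposition}\label{pr:lin}
Let $\gamma\in(0,\delta/2]$. For every $\kappa\in(0,\beta)$ outside a countable set, there are a finite-dimensional space $Z\subset\CC_c^\infty(\RR^d)$ and $C>0$ with the following property. Let $s_0\in\RR$, $v_0\in X\cap\CC^2(\RR^d)$ and $F\in\CC([s_0,\infty);X)$ be such that
$$
N:=e^{\kappa s_0}\|v_0\|_{\CC^2}+\sup_{s\ge s_0}e^{\kappa s}\|F(s)\|_{\CC^\gamma}<\infty\,.
$$
Then there is $z\in Z$ such that the mild solution to \eqref{lin} with $v(s_0)=v_0+z$ satisfies
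\begin{equation}\label{linest}
e^{\kappa s_0}\|z\|_{\CC^2}+e^{\kappa s}\left(\|v(s)\|_{\CC^2}+\|\partial_sv(s)\|_{L^\infty(B_{R+2})}\right)\le C\,N\,,\qquad s\ge s_0\,.
\end{equation}
For fixed $v_0$ and bounded $N$, both $z$ and $v(s)\in X$ are sequentially continuous with respect to the pointwise convergence of $F:[s_0,\infty)\to X$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{pr:lin}]
The operator $\mathcal L_0$ generates on $X$ the strongly continuous semigroup
$$
S_0(s)\phi(y)=e^{-\beta s}\big(e^{(1-e^{-s})\Delta}\phi\big)(e^{-s/2}y)\,.
$$
Its norm is at most $e^{-\beta s}$, both on $X$ and on $\CC^2$. The usual heat kernel estimates give
\begin{equation}\label{smooth}
\begin{aligned}
\|S_0(s)\phi\|_{\CC^1}&\le Ce^{-\beta s}\,(1+s^{-1/2})\,\|\phi\|_\infty\,,\\
\|S_0(s)\phi\|_{\CC^2}&\le Ce^{-\beta s}\,(1+s^{-1+\gamma/2})\,\|\phi\|_{\CC^\gamma}\,.
\end{aligned}
\end{equation}
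As $\mathcal B$ is bounded on $X$, the operator $\mathcal L_0+\mathcal B$ generates a semigroup $S$, and
$$
S(1)-S_0(1)=\int_0^1S(1-s)\,\mathcal B\,S_0(s)\dd s\,.
$$
Let $\eta\in(0,1)$. By \eqref{smooth} and the compact support of $Q$, the operators $\mathcal BS_0(s)$ with $s\in[\eta,1]$ map the unit ball of $X$ into a fixed compact set. The integral over $(\eta,1)$ is thus a compact operator, and the integral over $(0,\eta)$ has norm $O(\eta)$. Hence $S(1)-S_0(1)$ is compact. By the analytic Fredholm theorem, the part of the spectrum of $S(1)$ outside the closed disc of radius $e^{-\beta}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Take $\kappa\in(0,\beta)$ such that none of them has modulus $e^{-\kappa}$, and let $\Pi$ be the spectral projection associated with those of larger modulus. It is real, has finite rank and commutes with $S$, and $S$ extends to a group on its range. There is $\kappa_1>0$ such that
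$$
\|S(s)(1-\Pi)\|\le Ce^{-(\kappa+\kappa_1)s}\,,\qquad\|S(-s)\Pi\|\le Ce^{(\kappa-\kappa_1)s}\,,\qquad s\ge0\,.
$$
Since $\CC_c^\infty(\RR^d)$ is dense in $X$, it contains a subspace $Z$ which $\Pi$ maps bijectively onto $\Pi X$. We define $z\in Z$ by
$$
\Pi(v_0+z)=-\int_{s_0}^\infty S(s_0-s')\,\Pi F(s')\dd s'\,.
$$
Then $\|z\|_{\CC^2}\le CNe^{-\kappa s_0}$, and
\begin{align*}
v(s)={}&S(s-s_0)(1-\Pi)(v_0+z)+\int_{s_0}^sS(s-s')(1-\Pi)F(s')\dd s'\\
&-\int_s^\infty S(s-s')\,\Pi F(s')\dd s'\,.
\end{align*}
This gives $\|v(s)\|_\infty\le CNe^{-\kappa s}$, and the continuity statement follows by dominated convergence.

To estimate the derivatives, we write Duhamel's formula for $S_0$ with the source $\mathcal Bv+F$, and recall that $\kappa<\beta$. The first inequality in \eqref{smooth} bounds $\|v(s)\|_{\CC^1}$, and hence $\|\mathcal Bv(s)\|_{\CC^\gamma}$, by $CNe^{-\kappa s}$. The second one then gives the same bound for $\|v(s)\|_{\CC^2}$. The bound on $\partial_sv$ is read off from \eqref{lin}.
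\end{proof}

\section{Proof of Theorem~\ref{th:main}}

For each $j$, Proposition~\ref{pr:prof} provides a profile $(\Phi_j,\Psi_j)$ of mass $M_j$. The objects attached to it in Sections~\ref{sec:pme} and~\ref{sec:lin} carry the index $j$. Decreasing $\gamma$ and $\theta$ if necessary, we may take them independent of $j$. We then fix
$$
0<\kappa<\tfrac12\min\{\theta,\beta,1\}
$$
such that Proposition~\ref{pr:lin} applies to all the profiles.

Choose $\varrho>0$ such that the balls $B(x_j,4\varrho)$ are disjoint and contained in $\Omega$. Let $\chi\in\CC_c^\infty(B_{3\varrho})$ be non-negative and equal to $1$ on $B_{2\varrho}$, and put $\chi_j:=\chi(\cdot-x_j)$. Let also $\tilde\chi_j\in\CC_c^\infty(B_{R_j+2})$ be equal to $1$ on $B_{R_j+1}$. We write
$$
T=\tau e^{-s_0}\,,\qquad\lambda_0:=e^{-s_0/2}\,,\qquad\zeta:=e^{-\alpha(T-t)/\tau}=\exp(-\alpha e^{-s})\,,
$$
the factor $\zeta$ serving to remove the term $\alpha c$ from \eqref{PKS}. In what follows $s_0$ is large, and the constants $C$ do not depend on it.

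Let $\mathcal K$ be the set of families $(h_j,z_j)_{1\le j\le n}$, where $h_j$ is a continuous function on $[s_0,\infty)\times\overline{B_{R_j+2}}$ and $z_j\in Z_j$, such that
$$
\|h_j(s)\|_{W^{2,\infty}(B_{R_j+2})}\le e^{-\kappa s}\,,\qquad|\partial_sh_j|\le e^{-\kappa s}\,,\qquad\|z_j\|_{\CC^2}\le e^{-\kappa s_0}\,.
$$
This set is convex, and compact for the supremum norm by the Arzel\`a-Ascoli theorem. We construct a map from $\mathcal K$ to itself whose fixed points give solutions to \eqref{PKS}.

\smallskip
\noindent\emph{Step 1: the cells.} Given an element of $\mathcal K$, put
\begin{equation}\label{omega}
\omega_j:=\tilde\chi_j\left(\frac{\Psi_j+h_j}\zeta+\e\,\frac{|y|^2}4-\Psi_j\right).
\end{equation}
Then $\|\omega_j(s)\|_{W^{2,\infty}}+\|\partial_s\omega_j(s)\|_\infty\le Ce^{-\kappa s}$, so that \eqref{hyp} holds for large $s_0$. Let $U_j$ be the corresponding solution to \eqref{pme}. We have $\|\mathcal B_j(\omega_j-h_j)\|_{\CC^\gamma}\le C(e^{-s}+e^{-\beta s})$ and $|\zeta-1|\le\alpha e^{-s}$. By \eqref{track} and the choice of $\kappa$,
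\begin{equation}\label{est1}
\|\zeta U_j(s)-\Phi_j-\mathcal B_jh_j(s)\|_{\CC^\gamma}\le Ce^{-(1+\gamma)\kappa s}\,.
\end{equation}
Define $\rho_j$ from $U_j$ by \eqref{ssv} with $x_0=x_j$, and set $\rho:=\sum_j\rho_j$. For large $s_0$, the function $\rho_j(t)$ is supported in $B(x_j,(R_j+1)\lambda(t))\subset B(x_j,\varrho)$, and its mass is $M_j$.

\smallskip
\noindent\emph{Step 2: the chemical.} Let $c$ solve the second equation of \eqref{PKS} in $\Omega$, with this source $\rho$, the chosen boundary condition, and the initial datum
$$
c_0(x):=\frac{\lambda_0^{2-d}}{\zeta(s_0)}\sum_{j=1}^n\left[\chi_j(x)\,\Psi_j\left(\frac{x-x_j}{\lambda_0}\right)+z_j\left(\frac{x-x_j}{\lambda_0}\right)\right].
$$
The functions $z_j$ are small and supported in a fixed ball, on which $\Psi_j$ is bounded below. For large $s_0$ we thus have $0\le c_0\in\CC^2_c(\Omega)$, whence $c\ge0$. As $\rho$ is H\"older continuous on $[0,T']\times\overline\Omega$ for $T'<T$, the solution $c$ is classical. Since $\Psi_j(y)\le C|y|^{2-d}$, we also have $\|c_0\|_1\le C$, and therefore $\|c(t)\|_1\le C$ on $[0,T)$.

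In the annulus $\varrho<|x-x_j|<4\varrho$ the source $\rho$ vanishes. By \eqref{tail}, $c_0$ is there a bounded multiple of the fixed smooth function $\chi_j|x-x_j|^{2-d}$. Local estimates for the heat equation, up to the initial time, then give
\begin{equation}\label{annulus}
|c|+|\nabla c|+|D^2c|\le C\quad\mbox{ for }\;t\in[0,T)\,,\quad2\varrho\le|x-x_j|\le3\varrho\,.
\end{equation}
We now localize, setting
\begin{align*}
V_j(s,y)&:=\zeta\,\lambda^{d-2}\,(\chi_jc)(t,x_j+\lambda y)\,,\\
g_j(s,y)&:=-\zeta\,\lambda^d\,(2\nabla\chi_j\cdot\nabla c+c\,\Delta\chi_j)(t,x_j+\lambda y)\,.
\end{align*}
Since $\chi_j\rho=\rho_j$, the function $V_j$ solves
\begin{equation}\label{Vj}
\partial_sV_j=\mathcal L_0V_j+\zeta U_j+g_j\quad\mbox{ in }\RR^d\,,\qquad V_j(s_0)=\Psi_j+v_{0,j}+z_j\,,
\end{equation}
where $v_{0,j}(y):=(\chi(\lambda_0y)^2-1)\Psi_j(y)$. By \eqref{annulus} and \eqref{tail},
\begin{equation}\label{est2}
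\|g_j(s)\|_{\CC^1}\le Ce^{-ds/2}\,,\qquad\|v_{0,j}\|_{\CC^2}\le Ce^{-\beta s_0}\,.
\end{equation}

\smallskip
\noindent\emph{Step 3: the fixed point.} We apply Proposition~\ref{pr:lin} with the datum $v_{0,j}$ and the source
$$
F_j:=\zeta U_j-\Phi_j-\mathcal B_jh_j+g_j\,.
$$
It provides $\hat z_j\in Z_j$ and a solution $v_j$ to \eqref{lin} with $v_j(s_0)=v_{0,j}+\hat z_j$. We denote by $\hat h_j$ the restriction of $v_j$ to $[s_0,\infty)\times\overline{B_{R_j+2}}$. By \eqref{est1} and \eqref{est2}, the quantity $N$ in Proposition~\ref{pr:lin} is at most $Ce^{-\gamma\kappa s_0}$. Hence, by \eqref{linest}, the family $(\hat h_j,\hat z_j)_j$ belongs to $\mathcal K$ when $s_0$ is large.

The map $(h_j,z_j)_j\mapsto(\hat h_j,\hat z_j)_j$ is continuous. Indeed, along a convergent sequence in $\mathcal K$, the functions $U_j$ converge locally uniformly by Proposition~\ref{pr:pme}. Then $c$ converges in $L^\infty(0,T';L^1(\Omega))$ for $T'<T$, and in $\CC^2$ on the annuli in \eqref{annulus} by the same local estimates. Thus $F_j(s)$ converges in $X$ for each $s$. By Proposition~\ref{pr:lin}, the images converge pointwise, and hence uniformly since $\mathcal K$ is compact. Schauder's theorem now gives a fixed point.

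\smallskip
\noindent\emph{Step 4: conclusion.} At the fixed point we have $\hat z_j=z_j$ and $\mathcal B_jv_j=\mathcal B_jh_j$. Using $\mathcal L_0\Psi_j+\Phi_j=0$, we see that $\Psi_j+v_j$ solves \eqref{Vj}. In the variables $(t,x)$, the problem \eqref{Vj} is a Cauchy problem for the heat equation, whose bounded solutions are unique. Therefore
\begin{equation}\label{ident}
V_j=\Psi_j+v_j\,.
\end{equation}
In $B_{R_j+1}$, it follows from \eqref{omega} and \eqref{ident} that the potential in \eqref{pme} is
$$
\Psi_j+\omega_j=\lambda^{d-2}c(t,x_j+\lambda y)+\e\,\frac{|y|^2}4\,.
$$
As $U_j$ is supported in this ball, it solves \eqref{eqU}. In other words, $\rho_j$ solves the first equation of \eqref{PKS}. So does $\rho$, because the supports of the $\rho_j$ are disjoint. Hence $(\rho,c)$ is a solution to \eqref{PKS} on $[0,T)$, and $\rho(0)\in\CC^1_c(\Omega)$ since $G\in\CC^1(\RR)$.

Finally, \eqref{est1}, \eqref{linest} and \eqref{ident} give
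$$
\|U_j(s)-\Phi_j\|_\infty+\|\zeta^{-1}V_j(s)-\Psi_j\|_\infty\le Ce^{-\kappa s}\,,
$$
which implies \eqref{conv}. The other assertions of Theorem~\ref{th:main} follow from \eqref{conv} and Step~1. \qed

\section{Discussion}

The solutions constructed above show that \eqref{PKS} can blow up in finite time for every $d\ge3$, every $\tau>0$ and every mass above $M_c$. As in the parabolic-elliptic case \cite{BL09}, the whole mass collapses with a compactly supported profile, and the profiles of Section~\ref{sec:ode} are compared with the Lane-Emden function to reach masses close to $M_c$. There are two differences. First, the radius of the aggregate is of order $(T-t)^{1/2}$ instead of $(T-t)^{1/d}$, however small $\tau$ may be. Second, the masses of the profiles are unbounded. The reason appears in the proof of Lemma~\ref{le:ends}: as $\nu\to0$, the density develops a tail of size at least $|y|^{-d}$ over a longer and longer range.

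Theorem~\ref{th:main} produces particular solutions, and does not extend the energy criterion of \cite{LM17} to $d\ge5$. We have not proved that the profile of a given mass is unique, nor that it is stable. The operator $\mathcal L_0+\mathcal B$ has the eigenvalues $1$ and $1/2$, which reflect the choice of the blowup time and point. Stability would require, in particular, that it have no other eigenvalue with positive real part. It would also be interesting to know whether every blowup occurs at the rate $(T-t)^{-d/2}$. Finally, for Neumann conditions, a reflection argument suggests that a boundary point may absorb any mass larger than $M_c/2$, a case which we have not treated.

\end{document}
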